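\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\trop}{trop}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[Monge-Amp\`ere equations on all reflexive polytopes]{A staircase pairing and the Monge-Amp\`ere equation on all reflexive polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Optimal transport between the boundaries of dual polytopes describes the limit of degenerating toric Calabi-Yau hypersurfaces only under a stability condition, which often fails. We remove this condition by subtracting from the cost pairing the area of an explicit staircase. For every reflexive polytope, height function and polarization, the new transport potential is a real analytic solution of the Monge-Amp\`ere equation outside an explicit finite hyperplane arrangement, and the transport map is a homeomorphism. We deduce a formula for the non-Archimedean Calabi-Yau metric and prove Li's comparison property for these hypersurfaces in every dimension. Special Lagrangian torus fibrations exist over every compact set which avoids the arrangement.
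\end{abstract}
\maketitle

\section{Introduction}
Let $M$ and $N$ be dual lattices of rank $d+1\geq 2$ and let $\Delta\subset M_\bR$ be a reflexive polytope. Let $Y$ be a projective toric variety whose fan refines the normal fan of $\Delta$ and has rays generated by a set $\cN\subset\partial\Delta^\vee\cap N$. Fix an ample toric line bundle $L$ on $Y$, a set $\cM\subset \Delta\cap M\setminus\{0\}$ containing the vertices of $\Delta$, and a height function $h:\cM\to\bZ_{>0}$. We consider the anticanonical hypersurfaces
\begin{equation}\label{eq:family}
X_t=\Big\{\sum_{m\in\cM}y_m=1\Big\}\subset Y,\qquad y_m=\zeta_mt^{h(m)}z^m,
\end{equation}
where the coefficients $\zeta_m\in\bC^*$ are general. We assume that $X_t$ is smooth for small $t\neq0$, as it is when $Y$ is smooth.

The SYZ conjecture \cite{SYZ} and its refinement in \cite{KS} predict that the Ricci-flat metrics in $c_1(L)$ collapse to a real Monge-Amp\`ere metric on the boundary of a polytope $Q\subset N_\bR$ determined by $h$. It was proposed in \cite{HJMM} to find this metric by optimal transport between $\partial Q$ and the boundary of the polytope $P$ of $L$, with cost $-\langle p,x\rangle$. Li proved that this works if no vertex of $\Delta$ is orthogonal to a vertex of $\Delta^\vee$ \cite{LiToric}. Andreasson and Hultgren showed that it works precisely when a stability condition holds, and that this condition fails for at least 1542 of the 4319 reflexive polytopes of dimension three \cite{AH}.

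Li then suggested that $\langle p,x\rangle$ is only a first approximation to the correct pairing \cite{LiBasis}. A correct pairing is now known to exist for every polarized maximal degeneration, by Li \cite{LiVal} and Blum--Liu \cite{BL}, and this proves the metric SYZ conjecture. That pairing is a limit of valuations of bases whose existence comes from birational geometry. The theory yields a Monge-Amp\`ere equation on an unspecified open set of full measure. Hultgren and Khalid computed the pairing for the Fermat cubic curves, and observed that effective forms of the SYZ conjecture need more information about it \cite{HK}.

We give an elementary pairing which works for all the families \eqref{eq:family}. It only needs the following data. Let $\cM\subset M\setminus\{0\}$ and $\cN\subset N\setminus\{0\}$ be finite sets, each with the origin in the interior of its convex hull, such that
\begin{equation}\label{eq:reflexive}
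\langle m,n\rangle\leq1\qquad\text{for all } m\in\cM,\ n\in\cN.
\end{equation}
Given real functions $\lambda$ on $\cN$ and $h$ on $\cM$, put
\[
f_n(p)=\lambda(n)-\langle p,n\rangle,\qquad g_m(x)=h(m)-\langle m,x\rangle .
\]
We assume that the polytopes
\[
P=\{p\in M_\bR:f_n(p)\geq0\ \forall n\},\qquad Q=\{x\in N_\bR:g_m(x)\geq0\ \forall m\}
\]
have non-empty interior. Let $A=\partial P$ and $B=\partial Q$, let $\mu$ and $\nu$ be their lattice Lebesgue measures, and put $\kappa=\mu(A)/\nu(B)$.

Cut the relative interior of each facet of $Q$ along those hyperplanes $\{g_m=g_{m'}\}$ which do not contain it. We call the resulting open convex polytopes the \emph{chambers} of $B$ and write $B^\circ$ for their union. Chambers of $A$ and the set $A^\circ$ are defined in the same way, using the $f_n$.

\begin{definition}\label{def:pairing}
For $(p,x)\in A\times B$, let $G(p,x)$ be the area of the set of $(u,v)\in(0,\infty)^2$ such that
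\[
\langle m,n\rangle=0\quad\text{whenever}\quad f_n(p)<u\ \text{ and }\ g_m(x)<v .
\]
The \emph{staircase pairing} is $c(p,x)=\langle p,x\rangle-G(p,x)$.
\end{definition}

Thus $G$ is the area under the staircase generated by the points $(f_n(p),g_m(x))$ with $\langle m,n\rangle\neq0$. On a product of open facets it vanishes unless the two normals are orthogonal. The definition is symmetric in $P$ and $Q$.

We say that continuous functions $\Phi$ on $A$ and $\Psi$ on $B$ are \emph{conjugate} if
\[
\Psi(x)=\sup_{p\in A}\big(c(p,x)-\Phi(p)\big),\qquad \Phi(p)=\sup_{x\in B}\big(c(p,x)-\Psi(x)\big).
\]
Such functions are convex on each chamber. They therefore have Alexandrov Monge-Amp\`ere measures $\MA(\Phi)$ on $A^\circ$ and $\MA(\Psi)$ on $B^\circ$, normalized by the lattices.

\begin{theorem}\label{thm:MA}
For all data as above there is a conjugate pair $(\Phi,\Psi)$ such that
\begin{equation}\label{eq:MA}
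\MA(\Psi)=\kappa\nu\ \text{ on } B^\circ,\qquad \MA(\Phi)=\kappa^{-1}\mu\ \text{ on } A^\circ.
\end{equation}
It is unique up to an additive constant. It is the pair of Kantorovich potentials for the transport problem from $\mu$ to $\kappa\nu$ with cost $-c$.
\end{theorem}

Weak solutions of the Monge-Amp\`ere equation can be singular when $d\geq3$. Ours are not singular on any chamber.

\begin{theorem}\label{thm:regular}
The functions $\Phi$ and $\Psi$ are strictly convex and real analytic on every chamber. There is a homeomorphism $T:A\to B$ which is an optimal map from $\mu$ to $\kappa\nu$. The affine structure and the Monge-Amp\`ere metric of $B^\circ$ extend to the complement of
\[
\Sigma=(B\setminus B^\circ)\cap T(A\setminus A^\circ).
\]
Those of $A^\circ$ extend to $A\setminus T^{-1}(\Sigma)$, and $T$ is an isometry between these two manifolds under which the affine structures are Legendre dual.
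\end{theorem}

We return to the family \eqref{eq:family}, with $P$ the polytope of $L$. Let $X$ be the corresponding variety over $\bC((t))$. By \cite{BFJ}, $L$ has a continuous semipositive metric on $X^{\rm an}$, unique up to scaling, whose Monge-Amp\`ere measure is proportional to the limit of the Calabi-Yau volume forms. This is the non-Archimedean Calabi-Yau metric. Li's \emph{comparison property} \cite{LiSYZ} asks for a semistable snc model $\cX$ such that the potential of this metric factors through the retraction onto the dual complex of $\cX$ over all open $d$-dimensional faces. Finite base changes are allowed.

For $p\in A$ and $u>0$, put
\begin{equation}\label{eq:Iu}
I_u(p)=\{m\in\cM:\langle m,n\rangle=0\text{ for all $n$ with } f_n(p)<u\}.
\end{equation}
For $I\subset\cM$, let $F_I=1-\sum_{m\in I}y_m$ be the corresponding partial sum of the equation of $X$.

\begin{theorem}\label{thm:NA}
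In the toric trivialization of $L$, the non-Archimedean Calabi-Yau metric of \eqref{eq:family} has potential
\begin{equation}\label{eq:phi}
\phi=\sup_{p\in A}\Big(\log|z^p|+\int_0^\infty\log|F_{I_u(p)}|\,du-\Phi(p)\Big).
\end{equation}
It equals $\Psi\circ\trop$ over $B^\circ$. It is the pullback of a toric semipositive metric under a morphism to a projective space, whose components are products of monomials and the $F_I$. The comparison property holds.
\end{theorem}

The comparison property had been established in special cases, including certain families in projective space \cite{HJMM,PS} and families which are stable for the linear pairing \cite{LiToric,AH,DH,GY}. The general theorem of \cite{LiVal,BL} is a weak version, in which the open faces are replaced by an open set of full measure. Our proofs do not use it. Theorem~\ref{thm:NA} also supplies, for all the families \eqref{eq:family}, the change of ambient toric variety that \cite{AH} found to be necessary in an unstable example.

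Let $\Log_t=\log|z|/|\log|t||$ be the rescaled logarithm map to $N_\bR$.

\begin{corollary}\label{cor:SYZ}
Every compact set $K\subset B^\circ$ has a neighbourhood $V$ in $N_\bR$ with the following property. For small $t$, the Ricci-flat manifold $(X_t,c_1(L))$ has a special Lagrangian torus fibration on an open set containing $X_t\cap\Log_t^{-1}(V)$. On this region the rescaled Ricci-flat metric is asymptotic to the semi-flat metric of $\Psi$.
\end{corollary}

An explicit region of this kind was obtained for the simplex and the cube in \cite{AH}; see also \cite{AHJMM}.

\begin{remark}
Exchanging $(\cM,h)$ and $(\cN,\lambda)$ produces the Batyrev mirror family \cite{Bat}, with heights and polarization interchanged. When that family is also of the form \eqref{eq:family}, its limiting potential is $\Phi$, and Theorem~\ref{thm:regular} identifies the two limits.
\end{remark}

The map $T$ also explains the obstruction in \cite{AH}. Put $\sigma_n=P\cap\{f_n=0\}$ and $\tau_m=Q\cap\{g_m=0\}$. Following \cite{AH}, we call the data \emph{stable} if some optimal plan for the cost $-\langle p,x\rangle$ is supported on
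\[
S=\bigcup_{\langle m,n\rangle=1}\sigma_n\times\tau_m .
\]

\begin{corollary}\label{cor:stable}
The graph of $T$ is contained in the union of the sets $\sigma_n\times\tau_m$ with $\langle m,n\rangle\in\{0,1\}$. The data are stable if and only if the graph lies in $S$. In that case $\Phi$ and $\Psi$ are also Kantorovich potentials for the linear pairing.
\end{corollary}

The proof of Theorem~\ref{thm:MA} rests on two facts. First, the mixed Hessian of $c$ on a product of chambers has non-zero integer determinant. The linear pairing lacks this property exactly on orthogonal facets. Second, $\MA(\Psi)$ has mass at most $\mu(A)$ and $\MA(\Phi)$ has mass at most $\nu(B)$, for every conjugate pair. The second order condition for optimality then forces equality everywhere. The use of integral Jacobians to control the transport comes from \cite{LiToric}, and our Lemma~\ref{lem:straighten} extends the projection lemmas of \cite{LiToric,AH}. The regularity proof adapts Caffarelli's localization argument \cite{Caf}, in the form it takes for cross-curved costs in \cite{FKM}, to a cost which is not differentiable.

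We do not claim that $c$ equals the pairing of \cite{LiVal} on all of $A\times B$, or that $\Sigma$ is a minimal singular set; compare the semistable examples in \cite{AH}. Complete intersections and global Gromov-Hausdorff convergence are not treated.

\subsection*{Outline}
Section~\ref{sec:pairing} computes the mixed Hessian of $c$. Section~\ref{sec:projections} constructs convex charts adapted to $c$, and Section~\ref{sec:gradient} uses them to compare the $c$-gradient with the usual gradient. Theorems~\ref{thm:MA}, \ref{thm:regular} and~\ref{thm:NA} are proved in Sections~\ref{sec:MA}, \ref{sec:regular} and~\ref{sec:NA}. Section~\ref{sec:examples} contains the proof of Corollary~\ref{cor:stable} and examples. Corollary~\ref{cor:SYZ} is proved in the appendix.

\section{The Staircase Pairing}\label{sec:pairing}
By \eqref{eq:reflexive}, each element of $\cM$ pairs to $1$ with some element of $\cN$, and conversely. In particular all these vectors are primitive. We denote chambers of $A$ by $\alpha$ and chambers of $B$ by $\beta$. Every statement in Sections~\ref{sec:pairing}--\ref{sec:regular} has a mirror statement, with $A$ and $B$ exchanged, and we use both.

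For a proper subset $I\subset\cM$ and for $m\in\cM$, put
\[
\rho_I(x)=\min_{m'\notin I}g_{m'}(x),\qquad r_m(p)=\min\{f_n(p):\langle m,n\rangle\neq0\}.
\]
Then $\rho_\emptyset=0$ on $B$, and $I_u(p)=\{m:r_m(p)\geq u\}$. The set $I_u(p)$ is proper for $u>0$ and empty for large $u$. For $I\neq\emptyset$, let $a_I(p)$ be the length of $\{u>0:I_u(p)=I\}$, that is,
\[
a_I(p)=\Big(\min_{m\in I}r_m(p)-\max_{m\notin I}r_m(p)\Big)^+ .
\]
Integrating the heights of the columns of the staircase gives
\begin{equation}\label{eq:G}
G(p,x)=\int_0^\infty\rho_{I_u(p)}(x)\,du=\sum_Ia_I(p)\rho_I(x).
\end{equation}
The $a_I$ and $\rho_I$ are continuous, and affine on closed chambers. Hence $c$ is continuous, and affine in each variable on every $\bar\alpha\times\bar\beta$. If $p$ is a vertex of $P$, then $I_u(p)=\emptyset$ for all $u>0$, so $c(p,x)=\langle p,x\rangle$.

\begin{definition}\label{def:facing}
A pair $(p,x)\in A\times B$ is \emph{facing} if for every $(m,n)$ with $\langle m,n\rangle\neq0$ there is $(m',n')$ with
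\[
\langle m',n'\rangle=1,\qquad g_{m'}(x)\leq g_m(x),\qquad f_{n'}(p)\leq f_n(p).
\]
\end{definition}

This closed condition depends only on the weak orderings of the numbers $f_n(p)$ and $g_m(x)$. These orderings are constant on chambers. We may therefore speak of facing chambers, and define $A_\beta$ to be the compact set of $p\in A$ which face the points of $\beta$. The set $B_\alpha$ is defined in the same way.

Fix a chamber $\beta$ and enumerate $\cM=\{m_0,\dots,m_l\}$ so that
\[
0=g_{m_0}<g_{m_1}\leq\dots\leq g_{m_l}\qquad\text{on }\beta .
\]
Here $m_0$ is the normal of the facet containing $\beta$. If $g_m=g_{m'}$ on $\beta$, then $m-m'\in\bR m_0$. Slopes of affine functions on $\beta$ lie in $M_\bR/\bR m_0$, which we equip with the Lebesgue measure $|\cdot|$ of the lattice $M/\bZ m_0$. Put
\[
R_j(p)=\min_{i\leq j}r_{m_i}(p),\qquad b_j(p)=R_{j-1}(p)-R_j(p)\quad(j\geq1).
\]
Then $R_l=0$ and $b_j\geq 0$. For $R_j<u\leq R_{j-1}$, the first element outside $I_u(p)$ is $m_j$. So $G(p,x)=\sum_{j\geq1}b_j(p)g_{m_j}(x)$ for $x\in\bar\beta$, and the slope of $c(p,\cdot)$ on $\beta$ is
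\begin{equation}\label{eq:xi}
\xi_\beta(p)=p+\sum_{j\geq1}b_j(p)m_j\mod\bR m_0 .
\end{equation}
We write $\eta_\alpha(x)$ for the slope of $c(\cdot,x)$ on $\alpha$.

\begin{lemma}\label{lem:corners}
Let $p\in A$, and suppose $j=0$ or $b_j(p)>0$. Then there is $n_j\in\cN$ with
\[
f_{n_j}(p)=R_j(p),\qquad\langle m_j,n_j\rangle\neq0,\qquad\langle m_i,n_j\rangle=0\ \text{ for } i<j.
\]
If $p\in A_\beta$, we can choose $n_j$ with $\langle m_j,n_j\rangle=1$.
\end{lemma}
\begin{proof}
We have $R_j(p)=r_{m_j}(p)$. Let $n_j$ attain the minimum defining $r_{m_j}(p)$. If $j\geq1$, any $n$ with $f_n(p)<R_{j-1}(p)$ is orthogonal to $m_0,\dots,m_{j-1}$. This proves the first claim.

If $p\in A_\beta$, let $(m',n')$ be the pair given by Definition~\ref{def:facing} for $(m_j,n_j)$. If $j=0$, then $m'=m_0$. If $j\geq1$, then $n'$ is orthogonal to $m_0,\dots,m_{j-1}$, so $m'=m_i$ with $i\geq j$. Hence $g_{m'}=g_{m_j}$ on $\beta$ and $m'-m_j\in\bR m_0$. In both cases $\langle m_j,n'\rangle=1$, so $f_{n'}(p)=R_j(p)$, and we replace $n_j$ by $n'$.
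\end{proof}

\begin{lemma}\label{lem:det}
On each chamber $\alpha$, the Jacobian determinant of $\xi_\beta$ is a non-zero integer. It is $\pm1$ if $\alpha$ faces $\beta$.
\end{lemma}
Note that the differential of $\xi_\beta$ is the mixed Hessian of $c$ on $\alpha\times\beta$.
\begin{proof}
The indices $j$ in Lemma~\ref{lem:corners} and the vectors $n_j$ can be taken to be the same for all $p\in\alpha$. List the pairs $(m_j,n_j)$ in increasing order of $j$ as $(m^0,n^0),\dots,(m^k,n^k)$. The non-zero $b_j$ are the functions $f_{n^{i-1}}-f_{n^i}$. Since $R_l=0$, the vector $n^k$ is the normal of the facet containing $\alpha$. So the differential of $\xi_\beta$ is the map $(n^k)^\perp\to M_\bR/\bR m^0$ induced by
\[
\Lambda(q)=q+\sum_{i=1}^k\langle q,n^i-n^{i-1}\rangle m^i .
\]
As $m^0$ and $n^k$ are primitive, its determinant is, up to sign, the coefficient of $s$ in $\det(\Lambda+s\langle\cdot,n^k\rangle m^0)$. By the identity $\det(1+UV)=\det(1+VU)$, this coefficient is the determinant of the matrix with rows $e=0,\dots,k$ and columns
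\[
\big(\langle m^e,n^k\rangle\big)_e,\qquad\big(\delta_{ei}+\langle m^e,n^i-n^{i-1}\rangle\big)_e\quad(1\leq i\leq k).
\]
Let $C_i$ be the column whose entry in row $e$ is $\langle m^e,n^i\rangle-1$ for $e>i$ and $\langle m^e,n^i\rangle$ for $e\leq i$. The columns above are $C_k$ and $C_i-C_{i-1}$. So the determinant is $\pm\det(C_0,\dots,C_k)$. This matrix is triangular by Lemma~\ref{lem:corners}, and its determinant is $\prod_i\langle m^i,n^i\rangle$.
\end{proof}

\begin{lemma}\label{lem:injective}
The map $\xi_\beta$ is injective on $A_\beta$.
\end{lemma}
\begin{proof}
Suppose $p\neq p'$ lie in $A_\beta$ and have the same image. By \eqref{eq:xi}, $p'-p=\sum_{j\geq0}e_jm_j$, where $e_j=b_j(p)-b_j(p')$ for $j\geq1$. Let $j$ be the largest index with $e_j\neq0$. Exchanging $p$ and $p'$ if necessary, assume $e_j>0$. Then $R_j(p)=R_j(p')$, because $R_j=\sum_{i>j}b_i$. Lemma~\ref{lem:corners} applies to $p$ and $j$, and gives $n_j$ with $\langle m_j,n_j\rangle=1$ and
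\[
f_{n_j}(p')=f_{n_j}(p)-e_j<R_j(p').
\]
This contradicts the definition of $R_j(p')$.
\end{proof}

\section{Projections and Convexity}\label{sec:projections}
For $I\subset\cM$ and $n\in\cN$, put $\chi(I,n)=0$ if $n$ is orthogonal to all of $I$, and $\chi(I,n)=1$ otherwise. By \eqref{eq:reflexive}, $\langle m,n\rangle\leq\chi(I,n)$ for $m\in I$. Let $\mathcal S$ be the compact convex set of pairs $(p,a)$, where $p\in M_\bR$ and $a=(a_I)$ is a family of non-negative numbers indexed by the non-empty proper subsets of $\cM$, such that
\begin{equation}\label{eq:constraint}
\sum_Ia_I\chi(I,n)\leq f_n(p)\qquad\text{for all } n\in\cN .
\end{equation}
For $(p,a)\in\mathcal S$, define a function on $B$ by
\[
\psi_{p,a}(x)=\langle p,x\rangle-\sum_Ia_I\rho_I(x).
\]
Let $\mathcal C$ be the convex set of functions $\psi_{p,a}+k$ with $(p,a)\in\mathcal S$ and $k\in\bR$. If $p\in A$, then $\chi(I_u(p),n)=0$ for $u>f_n(p)$. Hence $(p,a(p))\in\mathcal S$, and $c(p,\cdot)\in\mathcal C$ by \eqref{eq:G}.

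The next lemma is the main combinatorial step. Its proof uses the uncrossing method familiar from submodular optimization.

\begin{lemma}\label{lem:straighten}
Let $\psi\in\mathcal C$ and let $\beta$ be a chamber. There are $p\in A_\beta$ and $k\in\bR$ such that $c(p,\cdot)+k\leq\psi$ on $B$, with equality on $\bar\beta$.
\end{lemma}
\begin{proof}
Order $\cM$ as in Section~\ref{sec:pairing}, and let $m(I)$ be the first element outside $I$. Then $\rho_I\leq g_{m(I)}$ on $B$, with equality on $\bar\beta$. Call $(p,a,k)\in\mathcal S\times\bR$ \emph{admissible} if $\psi_{p,a}+k\leq\psi$ on $B$, with equality on $\bar\beta$. The admissible triples form a non-empty compact set. Fix an interior point $x_*$ of $Q$. Among the admissible triples which minimize $\langle p,x_*\rangle+k$, choose one which maximizes $\sum a_I|I|^2$.

\emph{Step 1.} Suppose $a_I>0$ or $I=\emptyset$, and let $\delta>0$ be small. To \emph{convert} $I$ means to make the substitutions
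\[
a_I\mapsto a_I-\delta,\qquad p\mapsto p+\delta m(I),\qquad k\mapsto k-\delta h(m(I)),
\]
where the first is omitted if $I=\emptyset$. This adds $\delta(\rho_I-g_{m(I)})$ to $\psi_{p,a}+k$, a non-positive function which vanishes on $\bar\beta$. It lowers $\langle p,x_*\rangle+k$ by $\delta g_{m(I)}(x_*)>0$. It increases the slack in \eqref{eq:constraint} by $\delta(\chi(I,n)-\langle m(I),n\rangle)$. By minimality, every conversion violates \eqref{eq:constraint}. Hence there is $n(I)\in\cN$ such that
\begin{equation}\label{eq:blocked}
\langle m(I),n(I)\rangle=1,\qquad\chi(I,n(I))=0,\qquad\sum_Ja_J\chi(J,n(I))=f_{n(I)}(p).
\end{equation}

\emph{Step 2. The sets with $a_I>0$ form a chain.} Suppose that $a_I,a_J>0$ and that neither set contains the other. We may assume that $m(I)$ does not come after $m(J)$.

If $m(J)\in I$, then $m(I)$ comes strictly before $m(J)$, so $m(I)\in J$. Convert $I$ and $J$ simultaneously. The slack changes by
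\[
\delta\big(\chi(I,n)-\langle m(J),n\rangle+\chi(J,n)-\langle m(I),n\rangle\big)\geq0 .
\]
The new triple is admissible, contradicting minimality.

If $m(J)\notin I$, then $I\cup J$ is proper. Subtract $\delta$ from $a_I$ and $a_J$, and add $\delta$ to $a_{I\cup J}$ and, if $I\cap J\neq\emptyset$, to $a_{I\cap J}$. This preserves \eqref{eq:constraint}. We have $\rho_{I\cap J}=\min(\rho_I,\rho_J)$ and $\rho_{I\cup J}\geq\max(\rho_I,\rho_J)$. The last inequality is an equality on $\bar\beta$, where both sides equal $g_{m(J)}$. So the new triple is admissible, with the same $p$ and $k$ and a larger value of $\sum a_I|I|^2$. This is again a contradiction.

\emph{Step 3.} Write the chain as $I_1\supsetneq\dots\supsetneq I_s$ and put $I_{s+1}=\emptyset$. Let $u_i=a_{I_1}+\dots+a_{I_{i-1}}$ for $1\leq i\leq s+1$, and $u_{s+2}=\infty$. By \eqref{eq:blocked},
\begin{equation}\label{eq:ui}
f_{n(I_i)}(p)\leq u_i .
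\end{equation}
The case $i=1$ shows that $p\in A$. Let $u_i<u\leq u_{i+1}$. If $m\in I_i$ and $\langle m,n\rangle\neq0$, then $f_n(p)\geq u_{i+1}$ by \eqref{eq:constraint}. Thus $I_i\subset I_u(p)$. On the other hand, $m(I_i)\notin I_u(p)$ by \eqref{eq:ui}. It follows that $\rho_{I_i}\leq\rho_{I_u(p)}$, with equality on $\bar\beta$. Integrating in $u$ gives $c(p,\cdot)\leq\psi_{p,a}$, with equality on $\bar\beta$.

Finally, let $\langle m,n\rangle\neq0$ and choose $i$ with $u_i\leq f_n(p)<u_{i+1}$. As we just saw, $m\notin I_i$. So $g_{m(I_i)}\leq g_m$ on $\beta$, while $f_{n(I_i)}(p)\leq f_n(p)$. Hence $p\in A_\beta$.
\end{proof}

By Lemmas~\ref{lem:injective} and~\ref{lem:straighten}, for each $p\in A$ there is a unique $\pi_\beta(p)\in A_\beta$ with $\xi_\beta(\pi_\beta(p))=\xi_\beta(p)$. The mirror projection is denoted $\pi_\alpha:B\to B_\alpha$.

\begin{lemma}\label{lem:charts}
Let $\beta$ be a chamber.
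\begin{enumerate}
\item The map $\xi_\beta$ is a measure preserving homeomorphism from $A_\beta$ onto a $d$-dimensional convex polytope, and $A_\beta$ is a union of closed chambers.
\item For $x\in\bar\beta$ and $x'\in B$, the function $p\mapsto c(p,x')-c(p,x)$ is convex on $A_\beta$ in the coordinate $\xi_\beta$. Its value at $\pi_\beta(p)$ is at most its value at $p$.
\item There is a constant $C$ such that $C^{-1}\mu(E)\leq|\xi_\beta(E)|\leq C\mu(E)$ for all Borel sets $E\subset A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (3) follows from Lemma~\ref{lem:det}, since there are finitely many chambers. Let $\psi$ be a convex combination of functions $c(p_i,\cdot)$. The point $p\in A_\beta$ given by Lemma~\ref{lem:straighten} has the same slope as $\psi$ on $\beta$, and satisfies
\[
c(p,x')-c(p,x)\leq\psi(x')-\psi(x).
\]
This proves (2), and shows that $\xi_\beta(A_\beta)=\xi_\beta(A)$ is convex. The image has non-empty interior by (3). A continuous injection of a compact set is a homeomorphism onto its image. Since $\xi_\beta(A\setminus A^\circ)$ is nowhere dense, $A_\beta\cap A^\circ$ is dense in $A_\beta$. So $A_\beta$ is the union of the closures of the chambers facing $\beta$. On these the Jacobian is $\pm1$.
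\end{proof}

Let $\cF$ be the union of the sets $\bar\alpha\times\bar\beta$ over all facing pairs of chambers. By Lemma~\ref{lem:charts},
\begin{equation}\label{eq:F}
\cF=\bigcup_\beta A_\beta\times\bar\beta=\bigcup_\alpha\bar\alpha\times B_\alpha .
\end{equation}

\section{The $c$-gradient}\label{sec:gradient}
Let $(\Phi,\Psi)$ be any conjugate pair, and put
\[
D(p,x)=\Phi(p)+\Psi(x)-c(p,x)\geq0,\qquad\Gamma=\cF\cap\{D=0\}.
\]
The set $\{D=0\}$ is the graph of the $c$-gradient, and $\Gamma$ is the part of it which we keep.

\begin{lemma}\label{lem:gradient}
For $x\in\beta$, the map $\xi_\beta$ is a bijection from $\{p:(p,x)\in\Gamma\}$ onto the subdifferential $\partial\Psi(x)$ of $\Psi|_\beta$.
\end{lemma}
\begin{proof}
The fibre of $\cF$ over $x$ is $A_\beta$, so the map is injective. If $D(p,x)=0$, then $c(p,\cdot)-\Phi(p)$ touches $\Psi$ from below at $x$, so $\xi_\beta(p)\in\partial\Psi(x)$.

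Conversely, $\Psi|_\beta$ is the maximum of a compact family of affine functions. So any $\xi\in\partial\Psi(x)$ is a convex combination of slopes $\xi_\beta(p_i)$ with $D(p_i,x)=0$. The same combination of the functions $c(p_i,\cdot)-\Phi(p_i)$ belongs to $\mathcal C$ and touches $\Psi$ from below at $x$. By Lemma~\ref{lem:straighten}, so does $c(p,\cdot)+k$ for some $k$ and some $p\in A_\beta$ with $\xi_\beta(p)=\xi$. Then $k=-\Phi(p)$ and $D(p,x)=0$.
\end{proof}

Suppose $\Phi$ is differentiable at $p\in A^\circ$. By the mirror of Lemma~\ref{lem:gradient}, there is exactly one point $T(p)$ with $(p,T(p))\in\Gamma$. This defines a measurable map $T$ almost everywhere on $A$.

\begin{lemma}\label{lem:mass}
We have $\MA(\Psi)=(T_\#\mu)|_{B^\circ}$. In particular, $\MA(\Psi)$ has mass at most $\mu(A)$. Likewise, $\MA(\Phi)$ has mass at most $\nu(B)$.
\end{lemma}
\begin{proof}
For a compact set $E\subset\beta$, Lemmas~\ref{lem:charts} and~\ref{lem:gradient} give
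\[
|\partial\Psi(E)|=\mu\{p:(p,x)\in\Gamma\text{ for some }x\in E\}=\mu(T^{-1}(E)).\qedhere
\]
\end{proof}

\section{Monge-Amp\`ere Equation}\label{sec:MA}
We use Kantorovich duality for a continuous cost on compact spaces \cite[Theorem~5.10]{Villani}. There are a coupling $\gamma$ of $\mu$ and $\kappa\nu$ and a conjugate pair $(\Phi,\Psi)$ such that $D=0$ on the support of $\gamma$. Whenever this holds, $\gamma$ maximizes $\int c\,d\gamma$, the pair is called a pair of Kantorovich potentials, and $D$ vanishes on the support of every optimal coupling.

\begin{proof}[Proof of Theorem~\ref{thm:MA}]
Take $\gamma$, $\Phi$ and $\Psi$ as above. By Alexandrov's theorem, $\Phi$ and $\Psi$ have second order expansions almost everywhere, with Hessians $\nabla^2\Phi$ and $\nabla^2\Psi$. The determinants of these Hessians are the densities of the absolutely continuous parts of $\MA(\Phi)$ and $\MA(\Psi)$.

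Both marginals of $\gamma$ are absolutely continuous. So $\gamma$-almost every $(p,x)$ lies in a product of chambers and is a minimum point of $D$ at which both expansions exist. If $H$ is the mixed Hessian of $c$ at such a point, then
\[
\begin{pmatrix}\nabla^2\Phi(p)&-H\\-H^T&\nabla^2\Psi(x)\end{pmatrix}\geq0 .
\]
This implies $\det\nabla^2\Phi(p)\det\nabla^2\Psi(x)\geq(\det H)^2$, and the right hand side is at least $1$ by Lemma~\ref{lem:det}. Therefore
\begin{equation}\label{eq:amgm}
\kappa\det\nabla^2\Phi(p)+\kappa^{-1}\det\nabla^2\Psi(x)\geq2\qquad\gamma\text{-a.e.},
\end{equation}
with equality only if both terms equal $1$. By Lemma~\ref{lem:mass}, the integral of the left hand side against $\gamma$ is
\[
\kappa\int_A\det\nabla^2\Phi\,d\mu+\int_B\det\nabla^2\Psi\,d\nu\leq\kappa\nu(B)+\mu(A)=2\mu(A).
\]
Since $\gamma$ has mass $\mu(A)$, equality holds in \eqref{eq:amgm} almost everywhere. So the absolutely continuous parts of $\MA(\Psi)$ and $\MA(\Phi)$ are $\kappa\nu$ and $\kappa^{-1}\mu$. By Lemma~\ref{lem:mass} there is no mass left for singular parts. This proves \eqref{eq:MA}.

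Conversely, let $(\Phi,\Psi)$ be any conjugate pair satisfying \eqref{eq:MA}. Lemma~\ref{lem:mass} and equality of the total masses give
\begin{equation}\label{eq:push}
T_\#\mu=\kappa\nu .
\end{equation}
Thus $(\mathrm{id},T)_\#\mu$ is a coupling supported on $\{D=0\}$. It is therefore optimal, and $(\Phi,\Psi)$ is a pair of Kantorovich potentials. If $(\Phi',\Psi')$ is another such pair, then for almost every $x$ some $p$ lies in both $c$-gradients at $x$. Hence $\nabla\Psi=\nabla\Psi'$ almost everywhere. As both functions are continuous and $B$ is connected, $\Psi-\Psi'$ is constant.
\end{proof}

\section{Regularity and Tropical Affine Structure}\label{sec:regular}
From now on $(\Phi,\Psi)$ is the pair in Theorem~\ref{thm:MA}. For a compact set $E\subset B$, let $\Gamma(E)$ be the set of $p$ such that $(p,x)\in\Gamma$ for some $x\in E$. By \eqref{eq:push},
\begin{equation}\label{eq:GammaE}
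\mu(\Gamma(E))=\kappa\nu(E).
\end{equation}

Given $p_0\in A$, put
\[
u=D(p_0,\cdot),\qquad w_p=c(p,\cdot)-c(p_0,\cdot).
\]
Then $u=\sup_p(w_p-\Phi(p))+\Phi(p_0)$, and $D(p,\cdot)-(u-w_p)$ is constant. Suppose $p_0\in\bar\alpha$. By the mirror of Lemma~\ref{lem:charts}, every $w_p$ is convex on $B_\alpha$ in the coordinate $\eta_\alpha$, and $w_p\circ\pi_\alpha\leq w_p$. The function $u$ inherits both properties. In particular,
\begin{equation}\label{eq:localglobal}
\text{if } (p_0,x)\in\cF\text{ and $x$ is a local minimum of } D(p_0,\cdot),\text{ then }(p_0,x)\in\Gamma .
\end{equation}
Indeed, by \eqref{eq:F} we can choose $\alpha$ with $x\in B_\alpha$. By convexity $x$ minimizes $u$ on $B_\alpha$, hence on $B$, and the minimum of $u$ is zero.

We also note that if $x\neq x'$, then $w_p(x)\neq w_p(x')$ for some vertex $p$ of $P$. Otherwise $\langle p,x-x'\rangle$ would take the same value at all the vertices.

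\begin{lemma}\label{lem:onezero}
If $p_0\in\bar\alpha$, then $u$ has exactly one zero in $B_\alpha$.
\end{lemma}
\begin{proof}
There is at least one, since $u\circ\pi_\alpha\leq u$. Assume there are two. In this proof $C$ denotes constants independent of $\epsilon>0$.

Let $S_\epsilon=\{u\leq\epsilon\}$ and $S^\alpha_\epsilon=S_\epsilon\cap B_\alpha$. In the coordinate $\eta_\alpha$, the set $S^\alpha_\epsilon$ is a convex body. It has the same image under $\eta_\alpha$ as $S_\epsilon$, so Lemma~\ref{lem:charts} gives
\begin{equation}\label{eq:comparable}
0<\nu(S_\epsilon)\leq C\nu(S^\alpha_\epsilon).
\end{equation}
Let $S^0_\epsilon$ be the connected component of $S_\epsilon$ which contains $S^\alpha_\epsilon$. These compact connected sets decrease, as $\epsilon\to0$, to a compact connected set $K\subset\{u=0\}$ with more than one point. Choose $p_1$ such that $w_{p_1}$ is not constant on $K$. As $K$ is connected, some maximum point $x$ of $w_{p_1}|_K$ is a limit of points of $K$ which are not maximum points. Hence there are a chamber $\beta$ and points $x,y\in K\cap\bar\beta$ with
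\[
w_{p_1}(y)<w_{p_1}(x)=\max_Kw_{p_1}.
\]
For $s\geq0$, define
\[
Z(s)=\{\xi_\beta(p):p\in A,\ w_p\leq w_p(x)+s\text{ on }S^0_\epsilon\}.
\]
By Lemma~\ref{lem:charts}(2), we get the same set if we only use $p\in A_\beta$. Moreover,
\begin{equation}\label{eq:Zconvex}
(1-\theta)Z(s)+\theta Z(s')\subset Z((1-\theta)s+\theta s'),\qquad0\leq\theta\leq1 .
\end{equation}
Note that $\xi_0:=\xi_\beta(p_0)\in Z(0)$. The affine function $\ell(\xi)=\langle\xi-\xi_0,x-y\rangle$ satisfies $\ell(\xi_\beta(p))=w_p(x)-w_p(y)$. Put $C_0=2d+2$ and $Z=Z(C_0\epsilon)$.

\emph{Step 1: $|Z|\leq C\nu(S_\epsilon)$.} Suppose $w_p\leq w_p(x)+\epsilon/2$ on $S^0_\epsilon$, and let $x'$ minimize $D(p,\cdot)$ on $S_\epsilon^0$. Then
\[
u(x')\leq u(x)+w_p(x')-w_p(x)\leq\epsilon/2 .
\]
So $x'$ is an interior point of $S^0_\epsilon$, and a local minimum of $D(p,\cdot)$ on $B$. Choose $\beta'$ with $x'\in\bar\beta'$ and put $p'=\pi_{\beta'}(p)$. By Lemma~\ref{lem:charts}(2), $x'$ is also a local minimum of $D(p',\cdot)$. By \eqref{eq:localglobal}, $p'\in\Gamma(S_\epsilon)$. Thus $\xi_{\beta'}(p)\in\xi_{\beta'}(\Gamma(S_\epsilon))$ for some $\beta'$. By \eqref{eq:GammaE} and Lemma~\ref{lem:charts}(3), the set of such $p$ has measure at most $C\nu(S_\epsilon)$. Hence $|Z(\epsilon/2)|\leq C\nu(S_\epsilon)$. Finally, \eqref{eq:Zconvex} gives $|Z|\leq(2C_0)^d|Z(\epsilon/2)|$.

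\emph{Step 2: $|Z\cap\{|\ell|\leq C_0\epsilon\}|\geq\nu(S_\epsilon)/C$.} Let $S'$ be the image of the convex body $S^\alpha_\epsilon$ under the homothety of ratio $1/2$ about its barycentre. Let $(p,x')\in\Gamma$ with $x'\in S'$. Since $D(p,\cdot)\geq D(p,x')$, we have
\[
w_p\leq w_p(x')+\epsilon\qquad\text{on }S_\epsilon .
\]
Let $z\in S^\alpha_\epsilon$. The barycentre of a $d$-dimensional convex body divides every chord through it in a ratio of at most $d:1$. So $x'=C_0^{-1}z+(1-C_0^{-1})z'$ for some $z'\in S^\alpha_\epsilon$. Convexity of $w_p$ now gives
\[
w_p(z)\geq w_p(x')-(C_0-1)\epsilon .
\]
The same bound holds for all $z\in S_\epsilon$, since $\pi_\alpha(z)\in S^\alpha_\epsilon$ and $w_p(z)\geq w_p(\pi_\alpha(z))$. So $w_p$ has oscillation at most $C_0\epsilon$ on $S_\epsilon$. It follows that $\xi_\beta(\Gamma(S'))\subset Z\cap\{|\ell|\leq C_0\epsilon\}$. The claim follows from Lemma~\ref{lem:charts}(3), \eqref{eq:GammaE} and \eqref{eq:comparable}.

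\emph{Step 3.} The number $\delta_\epsilon=\max_{S^0_\epsilon}w_{p_1}-w_{p_1}(x)$ is non-negative and tends to zero with $\epsilon$. Put $\theta=\min(1,\epsilon/\delta_\epsilon)$, so that $\theta/\epsilon\to\infty$. By \eqref{eq:Zconvex}, $Z$ contains $\xi_0$ and $(1-\theta)\xi_0+\theta\xi_\beta(p_1)$. The range of $\ell$ on $Z$ therefore has length at least
\[
W=\theta\big(w_{p_1}(x)-w_{p_1}(y)\big),\qquad W/\epsilon\to\infty .
\]
The volume of a convex body is at least $1/d$ times its width in a given direction times the area of its largest section transverse to that direction. Hence
\[
|Z\cap\{|\ell|\leq C_0\epsilon\}|\leq\frac{2dC_0\epsilon}{W}|Z| .
\]
For small $\epsilon$ this contradicts Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Suppose $(p_0,x),(p_0,x')\in\Gamma$. Choose chambers with $p_0\in\bar\alpha\cap\bar\alpha'$, $x\in B_\alpha$ and $x'\in B_{\alpha'}$. The point $\pi_\alpha(x')$ is a zero of $u$ in $B_\alpha$, so it equals $x$ by Lemma~\ref{lem:onezero}. Hence $w_p(x)\leq w_p(x')$ for all $p$. The reverse inequality holds for the same reason, so $x=x'$. Thus $\Gamma$ is the graph of a map $T$ defined on all of $A$. By symmetry it is also a graph over $B$. Since $\Gamma$ is compact, $T$ is a homeomorphism. It is optimal by \eqref{eq:push}.

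If $\Psi$ were affine on a segment in $\beta$, two points of $\beta$ would share a subgradient. By Lemmas~\ref{lem:gradient} and~\ref{lem:injective} they would have the same preimage under $T$. So $\Psi$ is strictly convex on $\beta$. A strictly convex Alexandrov solution of $\det\nabla^2\Psi=\kappa$ is smooth \cite{Caf,Figalli}, and hence real analytic. The same applies to $\Phi$.

It remains to extend the affine structure. The set $B\setminus\Sigma$ is covered by the disjoint open sets $\beta$ and the disjoint open sets $T(\alpha)\subset B_\alpha$. On $T(\alpha)$ we use the coordinate $\eta_\alpha$ and the potential $\Psi-c(p_*,\cdot)$, for a fixed $p_*\in\alpha$. If $T(\alpha)$ meets $\beta$, then $\alpha$ faces $\beta$. By Lemma~\ref{lem:det} the transition map is affine with linear part in $\GL_d(\bZ)$, and the two potentials differ by an affine function. For $p\in\alpha$ and $x=T(p)$, the mirror of Lemma~\ref{lem:gradient} gives $\eta_\alpha(x)=\nabla\Phi(p)$, and
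\[
\Psi(x)-c(p_*,x)=\langle p-p_*,\eta_\alpha(x)\rangle-\Phi(p).
\]
So the potential on $T(\alpha)$ is the Legendre transform of $\Phi|_\alpha$. It is analytic with Hessian determinant $\kappa$, and $T|_\alpha$ is the gradient map, which is an isometry of the two Hessian metrics. The mirror statements hold on the sets $T^{-1}(\beta)$.
\end{proof}

\section{The Non-Archimedean Calabi-Yau Metric}\label{sec:NA}
We now consider the family \eqref{eq:family}. Normalize $|t|=e^{-1}$, and define $\trop$ on the analytic torus by $\langle m,\trop\rangle=\log|z^m|$. Then $\log|y_m|=-g_m\circ\trop$, and for $p\in M_\bR$ we write $\log|z^p|=\langle p,\trop\rangle$. Let $U_\beta=X^{\rm an}\cap\trop^{-1}(\beta)$. By \cite{BJ}, the normalized Calabi-Yau volume forms converge to a probability measure $\mu_0$ on the top-dimensional faces of the essential skeleton. The Calabi-Yau metric is characterized by $\MA(\phi)=(L^d\cdot X)\mu_0$ \cite{BFJ}.

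The description of $\mu_0$ in the next lemma is standard; compare \cite{HJMM,LiToric,GY}.

\begin{lemma}\label{lem:skeleton}
Each $U_\beta$ is isomorphic to the preimage of $\beta$ in a $d$-dimensional analytic torus, and so contains a canonical copy of $\beta$. The measure $\mu_0$ is $\nu/\nu(B)$, placed on these copies. For every proper subset $I\subset\cM$,
\begin{equation}\label{eq:FI}
\log|F_I|=-\rho_I\circ\trop\qquad\text{on }U_\beta .
\end{equation}
\end{lemma}
\begin{proof}
Let $m_0$ be the normal of the facet containing $\beta$. Complete $z_0=y_{m_0}$ to a system of toric coordinates $z_0,\dots,z_d$. Over $\beta$ the equation of $X$ is $z_0=1-\sum_{m\neq m_0}y_m$, and every term in the sum has absolute value less than $1$. Hensel's lemma gives $z_0$ as an analytic function of $z_1,\dots,z_d$. This proves the first claim.

If $m_0\notin I$, both sides of \eqref{eq:FI} vanish. If $m_0\in I$, use $F_I=\sum_{m\notin I}y_m$ on $X$. The largest terms on $U_\beta$ have exponents of the form $m+km_0$ with $k\in\bZ$, where $g_m=\rho_I$ on $\beta$. They satisfy $h(m+km_0)=h(m)+kh(m_0)$. Since $|y_{m_0}-1|<1$, their sum is
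\[
y_m\sum_k\frac{\zeta_{m+km_0}}{\zeta_m\zeta_{m_0}^k}
\]
up to smaller terms. The coefficient is non-zero for general $\zeta$, which proves \eqref{eq:FI}.

The holomorphic volume form is the residue of $F_\cM^{-1}\,d\log z_0\wedge\dots\wedge d\log z_d$. Choose a projective unimodular fan supported on $N_\bR\times\bR_{\geq0}$ on whose cones the function
\[
e(x,b)=\max\Big(0,\max_{m\in\cM}\big(\langle m,x\rangle-bh(m)\big)\Big)
\]
is linear. For general $\zeta$, all initial forms of $F_\cM$ define smooth hypersurfaces in the torus. So the closure of the torus part of $X$ meets the toric strata transversally, and is an snc model of a variety birational to $X$. By adjunction, the log discrepancy of the volume form along the divisor of a primitive vector $(x,b)$ is $e(x,b)$. This vanishes exactly when $b>0$ and $x/b\in Q$. A stratum meets the model only if its cone lies over the tropical hypersurface, whose intersection with $Q$ is $B$. A $d$-simplex in a facet $\tau_{m_0}$ corresponds to a toric curve, which meets the model in the single point $y_{m_0}=1$. Hence the top-dimensional faces of the essential skeleton, which is a birational invariant, are these simplices, each occurring once. Near the corresponding points the volume form is asymptotic to $\pm d\log z_1\wedge\dots\wedge d\log z_d$. So $\mu_0$ is proportional to $\nu$.
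\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NA}]
Choose a rational triangulation of $A$ which refines the closed chambers, with vertices $p_1,\dots,p_r$. Choose $l>0$ such that all $lp_i$ lie in $M$ and all $la_I(p_i)$ are integers. Put
\[
\vartheta_i=z^{lp_i}\prod_IF_I^{\,la_I(p_i)} .
\]
Every exponent of $F_I$ pairs with $n$ to at most $\chi(I,n)$. So \eqref{eq:constraint} shows that the Newton polytope of $\vartheta_i$ lies in $lP$, and $\vartheta_i$ is a section of $L^l$. At the vertices of $P$ these sections are monomials, so the $\vartheta_i$ have no common zero.

The functions $a_I$ are affine on each simplex. Regard the triangulation as a subcomplex of the standard simplex in $\bR^r$, with barycentric coordinates $s=(s_i)$. Then \eqref{eq:phi} becomes
\begin{equation}\label{eq:H}
\phi=H\Big(\frac{\log|\vartheta_1|}{l},\dots,\frac{\log|\vartheta_r|}{l}\Big),\qquad H(w)=\sup_s\Big(\sum_is_iw_i-\Phi\big(\textstyle\sum_is_ip_i\big)\Big),
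\end{equation}
where $s$ ranges over the subcomplex and $0\cdot(-\infty)=0$. Let $H_k$ be the supremum over $s\in k^{-1}\bZ^r$. Given $s$ and $w$, choose an index in the support of $s$ where $w_i$ is largest. Round the other coordinates of $s$ down to multiples of $1/k$, and put the remaining weight on that index. This stays in the same simplex, does not decrease $\sum s_iw_i$, and moves $s$ by $O(1/k)$. Since $\Phi$ is uniformly continuous, $H_k\to H$ uniformly. Each $H_k$ defines a toric Fubini-Study metric on projective space. So $H$ defines a continuous semipositive toric metric there, and $\phi$ is the continuous semipositive metric on $L$ pulled back from it by $[\vartheta_1:\dots:\vartheta_r]$.

By \eqref{eq:FI} and \eqref{eq:G}, the expression in the supremum in \eqref{eq:phi} equals $c(p,\trop)-\Phi(p)$ on $U_\beta$. Hence $\phi=\Psi\circ\trop$ on $U_\beta$. The non-Archimedean Monge-Amp\`ere operator is local. On a torus it sends the pullback of a convex function to $d!$ times its real Monge-Amp\`ere measure, placed on the skeleton \cite{CLD,BPS,Vilsmeier}. By Theorem~\ref{thm:MA} and Lemma~\ref{lem:skeleton}, the restriction of $\MA(\phi)$ to $\bigcup U_\beta$ is $d!\,\mu(A)\mu_0$. On the other hand, if $D_n$ are the toric divisors, the total mass of $\MA(\phi)$ is
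\[
L^d\cdot X=\sum_{n\in\cN}L^d\cdot D_n=d!\,\mu(A).
\]
Therefore $\MA(\phi)=(L^d\cdot X)\mu_0$, and $\phi$ is the Calabi-Yau metric.

It remains to produce the model. After a base change, take a semistable snc model of $X$ with a model $\mathcal L$ of $L$. The functions $\log\|\vartheta_i\|_{\mathcal L}$ are rational and piecewise affine on its dual complex. By \cite{KKMS}, a further base change and toroidal modification give a semistable snc model $\cX$ such that they are all affine on every simplex. The preimage of an open $d$-simplex under the retraction $r_\cX$ is the preimage of that simplex in a $d$-dimensional analytic torus. In a local frame of $\mathcal L$, each $\vartheta_i$ is a convergent Laurent series on this domain. Since its tropicalization is affine, one term strictly dominates the others throughout. Hence $\|\vartheta_i\|_{\mathcal L}$ factors through $r_\cX$ there. By \eqref{eq:H}, so does the potential of $\phi$ relative to $\mathcal L$.
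\end{proof}

\section{Stability and Examples}\label{sec:examples}

\subsection{The stable case}
\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Let $\alpha\subset\sigma_n$ and $\beta\subset\tau_m$ be chambers. If they are facing and $\langle m,n\rangle\neq0$, Definition~\ref{def:facing} applied to $(m,n)$ gives $\langle m,n\rangle=1$. This proves the first claim. Conversely, if $\langle m,n\rangle=1$, then $\alpha$ faces $\beta$.

Suppose that an optimal plan $\gamma$ for the linear pairing is supported on $S$. Since $G\geq0$ and $G=0$ on $S$, the plan $\gamma$ is also optimal for $c$. It is concentrated on $S\cap(A^\circ\times B^\circ)\subset\cF$, and hence on $\Gamma$. So its support is the graph of $T$, which therefore lies in $S$.

Now suppose that the graph of $T$ lies in $S$. Then $\Phi(p)+\Psi(x)=\langle p,x\rangle$ on the graph, and it suffices to prove $\Phi(p)+\Psi(x)\geq\langle p,x\rangle$ for $p$ and $x$ in open facets $\sigma_n$ and $\tau_m$. If $\langle m,n\rangle\neq0$, then $G(p,x)=0$ and we are done. Otherwise $m$ is tangent to $\sigma_n$. For almost every $q\in\sigma_n$, the function $G$ vanishes near $(q,T(q))$. So the derivative of $\Phi$ at $q$ in the direction $m$ is
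\[
\langle m,T(q)\rangle\leq h(m)=\langle m,x\rangle .
\]
Thus the Lipschitz function $\Phi(q)-\langle q,x\rangle$ does not increase when we move in $\sigma_n$ in the direction $m$. Starting from $p$, we reach a point $p'\in\sigma_{n'}$ with $\langle m,n'\rangle=1$. Then $G(p',x)=0$, and
\[
\Phi(p)+\Psi(x)-\langle p,x\rangle\geq\Phi(p')+\Psi(x)-\langle p',x\rangle=D(p',x)\geq0 .\qedhere
\]
\end{proof}

\subsection{Unstable examples}
\begin{example}\label{ex:boxes}
Let $\cM$ and $\cN$ consist of the vectors of two dual bases and their negatives, and let
\[
P=\prod_{i=0}^d[-\lambda_i,\lambda_i],\qquad Q=\prod_{i=0}^d[-h_i,h_i].
\]
Adding the vertices of the cube to $\cM$, with large heights, changes neither $Q$ nor $G$. For positive integers $\lambda_i,h_i$ we then get a family \eqref{eq:family} in $(\mathbb P^1)^{d+1}$.

The set $S$ pairs each facet of $P$ only with the corresponding facet of $Q$. These facets have measures proportional to $1/\lambda_i$ and $1/h_i$. So the data are unstable unless $h$ is proportional to $\lambda$. Theorems~\ref{thm:MA}--\ref{thm:NA} apply for all $h$ and $\lambda$. The function $G$ is the area under the staircase generated by the $d+1$ points
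\[
(\lambda_i-|p_i|,\ h_i-|x_i|).
\]
\end{example}

\begin{example}
In Example~\ref{ex:boxes}, take $d=1$, $P=[-2,2]\times[-1,1]$ and $Q=[-1,1]\times[-2,2]$. Parametrize the parts of $A$ and $B$ in the positive quadrant by arc lengths $a,b\in[0,3]$, measured from the first axis. When $1\leq a\leq3$ and $0\leq b\leq2$, we have $p=(3-a,1)$ and $x=(1,b)$. The linear pairing $3-a+b$ has vanishing mixed derivative there, and $G=(a-1)(2-b)$. Computing the other three products of edges in the same way gives
\[
c=ab+2-3(a-1)^+-3(b-2)^+\qquad\text{on }[0,3]^2 .
\]
The correction has restored the mixed derivative $1$. The map $T$ is $b=a$, and up to a constant $\Psi=b^2/2-3(b-2)^+$. The interval $1<a<2$ is transported between orthogonal edges, in agreement with Corollary~\ref{cor:stable}.
\end{example}

\appendix
\section{SYZ-fibration}
\begin{proof}[Proof of Corollary~\ref{cor:SYZ}]
We may assume that $K$ lies in one chamber $\beta$. Put $s=|\log|t||$ and use the coordinates $z_0,\dots,z_d$ from Lemma~\ref{lem:skeleton}. Choose a neighbourhood $V'$ of $K$ in $N_\bR$ whose closure meets the tropical hypersurface only in $\beta$. For small $t$, the functions $z_1,\dots,z_d$ are coordinates on $X_t\cap\Log_t^{-1}(V')$. There the volume form is $\pm(1+O(|t|^a))\,d\log z_1\wedge\dots\wedge d\log z_d$ for some $a>0$. Let $x\in\beta$ be the point determined by $s^{-1}\log|z_i|$, $1\leq i\leq d$.

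Let $\phi_t$ be the potential of the Ricci-flat metric in the toric trivialization of $L$. By \cite[Theorem~1.2]{LiBasis}, after adding constants, $s^{-1}\phi_t$ converges to the non-Archimedean Calabi-Yau potential in the $C^0$ hybrid topology. By Theorem~\ref{thm:NA} the limit is $\phi$, which is the uniform limit of the Fubini-Study potentials defined by the $H_k$. Thus, for large $k$ and then small $t$, the function $s^{-1}\phi_t$ is uniformly close to $H_k\big((\log|\vartheta_i|)/ls\big)$. The computation of dominant terms in Lemma~\ref{lem:skeleton} shows that $s^{-1}\log|F_I|+\rho_I(x)\to0$ uniformly on our region. Hence
\[
\sup_{X_t\cap\Log_t^{-1}(V')}\big|s^{-1}\phi_t-\Psi(x)\big|\to0 .
\]
By Theorem~\ref{thm:regular}, $\Psi$ is a smooth solution of the real Monge-Amp\`ere equation on all of $\beta$. This is the situation treated in \cite[Section~4]{LiSYZ} and \cite[Section~2.7]{LiVal}. Savin's small perturbation theorem \cite{Savin}, applied on local universal covers, upgrades uniform convergence of the potentials to smooth convergence over a smaller neighbourhood of $K$. Zhang's theorem \cite{Zhang} then deforms the semi-flat tori to a special Lagrangian fibration, which covers $X_t\cap\Log_t^{-1}(V)$ for a slightly smaller neighbourhood $V$.
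\end{proof}

\begin{thebibliography}{AHJMM}

\bibitem[AH]{AH} R. Andreasson and J. Hultgren, \emph{Solvability of Monge-Amp\`ere equations and tropical affine structures on reflexive polytopes}, arXiv:2303.05276.

\bibitem[AHJMM]{AHJMM} R. Andreasson, J. Hultgren, M. Jonsson, E. Mazzon and N. McCleerey, \emph{Regularity of the solution to a real Monge-Amp\`ere equation on the boundary of a simplex}, arXiv:2403.01620.

\bibitem[Bat]{Bat} V. Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi-Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem[BL]{BL} H. Blum and Y. Liu, \emph{Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Solution to a non-Archimedean Monge-Amp\`ere equation}, J. Amer. Math. Soc. 28 (2015).

\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).

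\bibitem[BPS]{BPS} J. I. Burgos Gil, P. Philippon and M. Sombra, \emph{Arithmetic geometry of toric varieties. Metrics, measures and heights}, Ast\'erisque 360 (2014).

\bibitem[Caf]{Caf} L. Caffarelli, \emph{A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity}, and \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).

\bibitem[CLD]{CLD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem[DH]{DH} T. Delcroix and J. Hultgren, \emph{SYZ and optimal transport stability of Weyl polytopes}, arXiv:2406.02068.

\bibitem[Fig]{Figalli} A. Figalli, \emph{The Monge-Amp\`ere equation and its applications}, European Mathematical Society, 2017.

\bibitem[FKM]{FKM} A. Figalli, Y.-H. Kim and R. McCann, \emph{H\"older continuity and injectivity of optimal maps}, Arch. Ration. Mech. Anal. 209 (2013).

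\bibitem[GY]{GY} K. Goto and Y. Yamamoto, \emph{Toric degenerations of Calabi-Yau complete intersections and metric SYZ conjecture}, arXiv:2407.09133.

\bibitem[HJMM]{HJMM} J. Hultgren, M. Jonsson, E. Mazzon and N. McCleerey, \emph{Tropical and non-Archimedean Monge-Amp\`ere equations for a class of Calabi-Yau hypersurfaces}, arXiv:2208.13697.

\bibitem[HK]{HK} J. Hultgren and S. Khalid, \emph{Valuatively independent bases for the Fermat family of cubic curves}, arXiv:2604.16296.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[Li1]{LiSYZ} Y. Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. 172 (2023).

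\bibitem[Li2]{LiToric} Y. Li, \emph{Metric SYZ conjecture for certain toric Fano hypersurfaces}, arXiv:2301.12983.

\bibitem[Li3]{LiBasis} Y. Li, \emph{Degeneration of Calabi-Yau metrics and canonical basis}, arXiv:2505.11087.

\bibitem[Li4]{LiVal} Y. Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

\bibitem[PS]{PS} L. Pille-Schneider, \emph{Hybrid toric varieties and the non-archimedean SYZ fibration on Calabi-Yau hypersurfaces}, arXiv:2210.05578.

\bibitem[Sav]{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[SYZ]{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B 479 (1996).

\bibitem[Vill]{Villani} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\bibitem[Vils]{Vilsmeier} C. Vilsmeier, \emph{A comparison of the real and non-archimedean Monge-Amp\`ere operator}, arXiv:1912.06220.

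\bibitem[Zh]{Zhang} Y. Zhang, \emph{Collapsing of Calabi-Yau manifolds and special Lagrangian submanifolds}, Univ. Iagel. Acta Math. 54 (2017).

\end{thebibliography}

\end{document}
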